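\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{mtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question*}{Question}
\theoremstyle{remark}
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Synchronization under aperiodic noise]{Synchronization of circle diffeomorphisms under every aperiodic noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
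We study random iterations of $C^1$ diffeomorphisms $f_\alpha+t$ of the circle driven by an arbitrary stationary ergodic process. We prove that finitely many diffeomorphisms, no two of which differ by a rotation, synchronize locally and exponentially fast for Lebesgue almost every $t$, provided only that the process is not periodic. No independence, mixing or positive entropy is needed. The result follows from nonlinear versions of Kotani's theorems on topological determinism and on the support. As an application, we show that under Sturmian noise, and more generally under Boshernitzan's condition, the rotation number is a complete devil's staircase.
\end{abstract}

\keywords{Random iteration of maps, synchronization, Kotani theory, complex rotation number, mode-locking.}
\subjclass[2020]{37E10, 37H15, 37E45, 60G10.}

\maketitle

\section{Introduction}

Take a family $\{f_\alpha\}_{\alpha\in E}$ of homeomorphisms of the circle $S^1$ and a stationary ergodic sequence $\omega=(\omega_n)$ of elements of $E$, which we call the \emph{noise}. The compositions
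$$
f^n_\omega=f_{\omega_{n-1}}\circ\dots\circ f_{\omega_0}
$$
\emph{synchronize locally} at a point $x$ if there are $c>0$ and a neighbourhood $I$ of $x$ with
\begin{equation}\label{sync}
\operatorname{diam}f^n_\omega(I)\le e^{-cn}\quad\text{for all }n\ge0.
\end{equation}
Suppose that the maps have no common invariant measure. Malicet \cite{Malicet} proved that then \eqref{sync} holds almost surely if the noise is i.i.d. Matias \cite{Matias} proved the same for a class of Markov chains with transition densities bounded above and below, and asked what can be said for non-Markovian noise.

Both proofs use the invariance principle \cite{Led,Crauel,AV,Malicet}. Roughly, it says that in the absence of contraction an invariant measure determined by the past of the noise is also determined by its future. This is informative only if the noise is genuinely random. For a finitely valued process of zero entropy, such as the Fibonacci sequence, the past and the future determine each other almost surely, and the principle says nothing.

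We show that synchronization does not require randomness. Put the maps in the standard family $f_\alpha+t$, $t\in\R$. Theorem \ref{finite} says that \emph{finitely many $C^1$ diffeomorphisms, no two of which differ by a rotation, synchronize for almost every $t$ under every ergodic noise that is not periodic.} More precisely, there are finitely many random attractors and repellers, and \eqref{sync} holds at every point other than the repellers. Periodic noise has to be excluded, by Arnold's linearization theorem \cite{Arnold}. A null set of parameters has to be excluded too, even for mixing Markov chains (Example \ref{sharp}).

We deduce this from Theorem \ref{general}, which concerns compact families of maps. If synchronization fails on a set of parameters of positive measure, then the past determines the future, up to rotations, for \emph{every} sequence in the support of the noise. As an application, Theorem \ref{locking} shows that under Sturmian noise almost every parameter is mode-locked, however small the nonlinearity is.

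These results have linear prototypes in the theory of ergodic Schr\"odinger operators. They are Kotani's theorems on determinism, on the support and on finitely valued potentials \cite{K84,K85,K89}, surveyed in \cite{Damanik}, and the zero measure spectrum theorem of Damanik and Lenz \cite{DL}. Avila and Krikorian \cite{AK} extended part of Kotani's theory to monotone families of $SL(2,\R)$ cocycles. Kotani's theory depends on the action of M\"obius maps on the disc, which has no direct counterpart for general diffeomorphisms. For these, the known results include the regularity of the rotation number \cite{GK,DGK}, nonzero exponents for a positive measure set of parameters under geometric conditions \cite{Jager}, and density of mode-locking for generic forcing \cite{WZ}.

In place of the disc we use Arnold's construction of complex rotation numbers \cite{ArnoldBook}, studied for a single map by Risler \cite{Risler} and by Buff and Goncharuk \cite{BG}. We glue annuli along the maps $f_{\omega_n}$ and uniformize the resulting cylinder. A preparatory argument shows that, at almost every parameter where synchronization fails, the uniformization converges to an invariant measure for \emph{almost every} sequence. This does not suffice, since in zero entropy the sequences that share their past with another one may form a null set. The main step is the passage to \emph{every} sequence in the support. For this we use Green's function of the double cover of the cylinder. It produces functions of the parameter that are bounded in a Hardy space uniformly in the sequence. A positivity property of their boundary values then forces the invariant measure to depend continuously on the sequence.

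\subsection*{Organization of the paper}
The definitions and the main theorems are in Section \ref{statements}. Section \ref{prep} contains the preparatory material. Theorems \ref{general} and \ref{finite} are proved in Sections \ref{proofone} and \ref{prooftwo}. Section \ref{modelock} derives Theorem \ref{locking}, and Section \ref{future} discusses what remains open.

\section{Statement of results}\label{statements}

\subsection{Random iterations with ergodic noise}
Let $S^1=\R/\Z$ and let $E$ be a compact metric space. For $\alpha\in E$, let $f_\alpha$ be an increasing $C^1$ diffeomorphism of $\R$ with $f_\alpha(x+1)=f_\alpha(x)+1$. We use the same symbol for the induced map of $S^1$. We assume that $f_\alpha(x)$ and $f'_\alpha(x)$ are continuous in $(\alpha,x)$, and we put $\kappa=\max|\log f_\alpha'(x)|$.

Let $\Sigma=E^\Z$, let $\sigma$ be the shift, and let $\PP$ be an ergodic $\sigma$-invariant probability measure on $\Sigma$. For $t\in\R$ define
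$$
F_t(\omega,x)=(\sigma\omega,f_{\omega_0}(x)+t),\qquad F_t^n(\omega,x)=(\sigma^n\omega,f^n_{t,\omega}(x))\quad(n\in\Z).
$$
By an \emph{invariant measure} we mean an $F_t$-invariant probability measure $\mu$ on $\Sigma\times S^1$ with first marginal $\PP$. Its \emph{exponent} is $\lambda(\mu)=\int\log f'_{\omega_0}(x)\,d\mu$. The \emph{rotation number} \cite{Herman} is
$$
\rot(t)=\int(f_{\omega_0}(x)+t-x)\,d\mu.
$$
It differs from $\frac1n\int f^n_{t,\omega}(0)\,d\PP$ by at most $1/n$. Hence it does not depend on $\mu$, and it is continuous and nondecreasing, with $\rot(t+1)=\rot(t)+1$.

We call $t$ a \emph{Morse--Smale parameter} for $\PP$ if there are $c>0$, $d\ge1$ and measurable $F_t$-invariant families of disjoint sets $A(\omega),R(\omega)\subset S^1$, of $d$ points each, such that for $\PP$-almost every $\omega$:
\begin{enumerate}
\item[(i)] the points of $A(\omega)$ and $R(\omega)$ alternate on the circle;
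\item[(ii)] $\sup_{n\ge0}e^{cn}(f^n_{t,\omega})'$ is bounded on compact subsets of $S^1\setminus R(\omega)$;
\item[(iii)] $\sup_{n\ge0}e^{cn}(f^{-n}_{t,\omega})'$ is bounded on compact subsets of $S^1\setminus A(\omega)$.
\end{enumerate}
In this case \eqref{sync} holds at every $x\notin R(\omega)$, and the orbit of $x$ approaches that of a point of $A(\omega)$ exponentially fast. By Poincar\'e recurrence, every invariant measure is then carried by $A\cup R$. The Morse--Smale property depends only on $t$ modulo $1$. ``Almost every $t$'' always refers to Lebesgue measure.

\subsection{Determinism and the support of the noise}
Our first theorem gives conditions for synchronization that involve $\PP$ only through its topological support.

\begin{mtheorem}\label{general}
Let $\PP$ be an ergodic measure on $\Sigma$.
\begin{enumerate}
\item[(i)] Suppose that there are $\omega,\omega^*\in\supp\PP$, with $\omega_n=\omega_n^*$ for all $n<0$, such that the function $f^n_{0,\omega}-f^n_{0,\omega^*}$ is nonconstant for some $n\ge1$. Then almost every $t$ is Morse--Smale for $\PP$.
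\item[(ii)] Let $\QQ$ be an ergodic measure with $\supp\QQ\subset\supp\PP$. Then almost every $t$ that is Morse--Smale for $\QQ$ is Morse--Smale for $\PP$.
\end{enumerate}
\end{mtheorem}

\begin{example}[Quasiperiodic forcing with a jump]\label{jump}
Let $g(x)=x+\frac a{2\pi}\sin2\pi x$ with $0<a<1$, and consider
$$
x_{n+1}=g(x_n)+V(\theta+n\gamma)+t.
$$
Here $\gamma$ is irrational, and $V\colon S^1\to\R$ is continuous except for one jump, of non-integer size, at $\theta_0$. The two sequences of one-sided limits $V(\theta_0+n\gamma\pm0)$ lie in the support and differ only at $n=0$. Since $g'$ has least period $1$, their second iterates have different derivatives. Thus almost every $t$ is Morse--Smale. For Schr\"odinger operators this use of a jump is due to Damanik and Killip \cite{DK}.
\end{example}

\subsection{Finitely many maps}
We say that the family $\{f_\alpha\}$ is \emph{separating} if, whenever $\omega_0\ne\omega_0^*$, the function $f^n_{0,\omega}-f^n_{0,\omega^*}$ is nonconstant for some $n\ge1$. This holds with $n=1$ if no two of the maps differ by a constant. It holds with $n=2$ for additive noise $f_\alpha=g+\xi_\alpha$, where $g$ is as in Example \ref{jump} and the $\xi_\alpha$ are distinct modulo $1$. Some condition of this kind is needed, since rotations never synchronize. We call $\PP$ \emph{aperiodic} if it is not carried by a periodic orbit.

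\begin{mtheorem}\label{finite}
Let $\{f_\alpha\}$ be a finite separating family of $C^1$ diffeomorphisms, and let $\PP$ be any aperiodic ergodic measure. Then almost every $t$ is Morse--Smale for $\PP$.
\end{mtheorem}

\begin{example}[Sharpness]\label{sharp}
For constant noise and an analytic map close to a rotation, the parameters at which the map is conjugate to a rotation have positive measure \cite{Arnold}. So aperiodicity is needed.

Next, let $E=\{0,1\}^2$ and $f_{(i,j)}(x)=h_j(h_i^{-1}(x)+\gamma)$, where the diffeomorphisms $h_0,h_1$ and the number $\gamma$ are chosen so that the four derivatives are distinct. Let $\omega_n=(\xi_n,\xi_{n+1})$, with $\xi_n$ independent coin tosses. This is a mixing Markov chain, but the maps $f^n_{0,\omega}(x)=h_{\xi_n}(h_{\xi_0}^{-1}(x)+n\gamma)$ are uniformly bi-Lipschitz. So ``almost every $t$'' cannot be replaced by ``every $t$''.
\end{example}

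\subsection{Mode-locking}
For finite $E$, let $\eta(n)$ be the least positive probability of a word of length $n$. \emph{Boshernitzan's condition} is $\limsup_n n\eta(n)>0$. It holds for all Sturmian subshifts and all primitive substitution subshifts; see \cite{DL} for these and further examples.

\begin{mtheorem}\label{locking}
In the setting of Theorem \ref{finite}, assume that $\PP$ satisfies Boshernitzan's condition. Then $\rot$ is locally constant on an open set of full Lebesgue measure.
\end{mtheorem}

\section{The complex rotation number}\label{prep}

The aim of this section is Proposition \ref{density}, which describes $\PP$-typical sequences at parameters that are not Morse--Smale.

\subsection{Nonzero exponents}
The following argument is of a standard type; compare \cite{LeJan,SS} and, for i.i.d. noise, \cite{Malicet}.

\begin{proposition}\label{MS}
If no ergodic invariant measure of $F_t$ has zero exponent, then $t$ is Morse--Smale.
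\end{proposition}

\begin{proof}
We omit $t$ from the notation. Suppose that $(f^n_\omega)'(x)\le Ce^{-2bn}$ for all $n\ge0$, where $b>0$. Choose $\delta>0$ so that every $\log f_\alpha'$ varies by at most $b$ on arcs of length $\delta$. By induction on $n$, we have $(f^n_\omega)'\le Ce^{-bn}$ within distance $\delta/C$ of $x$. Hence the invariant set
$$
U(\omega)=\{x:\limsup_{n\to\infty}\tfrac1n\log(f^n_\omega)'(x)<0\}
$$
is the union of the open rational arcs on which $(f^n_\omega)'$ decays uniformly and exponentially. Its complement $R(\omega)$ is compact and depends measurably on $\omega$. It is nonempty because $\int_0^1(f^n_\omega)'=1$.

The sequence $m_n(\omega)=\min_{R(\omega)}\log(f^n_\omega)'$ is superadditive. By Kingman's theorem, $m_n(\omega)/n$ and $m_n(\sigma^{-n}\omega)/n$ converge almost surely to the same constant $m$. Choose measurable minimizers $x_n(\omega)$, and let $\mu$ be a limit point of the measures
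$$
\frac1n\sum_{k=0}^{n-1}\int\delta_{F^k(\omega,x_n(\omega))}\,d\PP(\omega).
$$
Then $\mu$ is invariant and $\lambda(\mu)=m$. Since the first marginal is fixed, the mass of $B\times I$ is lower semicontinuous along this sequence for every Borel set $B$ and open arc $I$. Thus $\mu$ is carried by $R$. By Birkhoff's theorem its ergodic components have nonnegative exponents. These are positive by hypothesis, so $m>0$.

Define $U^-(\omega)$ and its complement $A(\omega)$ in the same way, using $f^{-n}_\omega$. Almost surely $(f^{-n}_\omega)'\le e^{-mn+o(n)}$ on $R(\omega)$, so $R\subset U^-$. Symmetrically, $(f^n_\omega)'\le e^{-m'n+o(n)}$ on $A(\omega)$ for some $m'>0$, and $A\subset U$.

The set $R(\omega)$ is covered by finitely many arcs, say $k(\omega)$, whose backward images have lengths tending to $0$. Suppose that, with positive probability, $R$ contains $j$ points at mutual distances greater than some $\delta'>0$. Then so does $R(\sigma^{-n}\omega)$ for infinitely many $n$, and hence $j\le k(\omega)$ almost surely. So $R$ is finite, of constant cardinality $d$. Likewise $A$ has constant finite cardinality $d'$.

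Two points of $A(\omega)$ cannot lie in the same component of $U(\omega)$. Otherwise the least gap of $A(\sigma^n\omega)$ would tend to $0$, contradicting recurrence. Thus $d'\le d$. By symmetry $d'=d$, and the points alternate.

Finally, let $K\subset U(\omega)$ be a compact arc containing a point $a\in A(\omega)$. The length of $f^n_\omega(K)$ tends to $0$, so $\log(f^n_\omega)'=\log(f^n_\omega)'(a)+o(n)$ uniformly on $K$. The same holds backwards. Any $c$ with $0<c<\min(m,m')$ therefore has the required properties.
\end{proof}

\subsection{Uniformization}
Let $\HH$ be the upper half-plane. For $\tau\in\HH$ let $S_\tau=\{z\in\C:0\le\im z\le\im\tau\}$.

We use the measurable Riemann mapping theorem with parameters \cite{AB}. Every measurable function of modulus at most $k<1$ is the complex dilatation of a unique quasiconformal homeomorphism of $\C$ fixing $0$ and $1$. If dilatations with a common bound $k$ converge almost everywhere, the homeomorphisms converge locally uniformly. If the dilatation depends holomorphically on a parameter, so does the value of the homeomorphism at each point.

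\begin{proposition}\label{unif}
For $\tau\in\HH$ and $\omega\in\Sigma$ there are a number $a_\tau(\omega)\in\C$ and an injective map $\Phi_{\tau,\omega}\colon S_\tau\to\C$, holomorphic in the interior, with $\Phi_{\tau,\omega}(z+1)=\Phi_{\tau,\omega}(z)+1$ and
\begin{equation}\label{glue}
\Phi_{\tau,\sigma\omega}(f_{\omega_0}(x)+\tau)=\Phi_{\tau,\omega}(x)+a_\tau(\omega),\qquad x\in\R.
\end{equation}
They do not depend on $\PP$, and they have the following properties.
\begin{enumerate}
\item[(i)] Both $a_\tau(\omega)$ and $\Phi_{\tau,\omega}(z)$ are jointly continuous in all variables.
\item[(ii)] Both $a_\tau(\omega)$ and $u_{\tau,\omega}(x):=\Phi_{\tau,\omega}(x+\tau/2)$, for $x\in\R$, are holomorphic in $\tau$.
\item[(iii)] The holomorphic function $\rho(\tau)=\int a_\tau\,d\PP$ satisfies
$$
\im\rho(\tau)=\int\mathcal A_\tau\,d\PP,\quad\text{where}\quad\mathcal A_\tau(\omega)=\int_0^{\im\tau}\!\!\int_0^1|\Phi'_{\tau,\omega}(x+iy)|^2\,dx\,dy.
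$$
\end{enumerate}
\end{proposition}

\begin{proof}
Map the band $B_n=\{-n\le\im w\le1-n\}$ diffeomorphically onto $S_\tau$ by
$$
\chi_n(x+i(s-n))=(1-s)x+sf_{\omega_{n-1}}(x)+s\tau,\qquad0\le s\le1.
$$
The dilatation of $\chi_n$ is $(1+i\zeta)/(1-i\zeta)$, where
$$
\zeta=\frac{f_{\omega_{n-1}}(x)-x+\tau}{1-s+sf'_{\omega_{n-1}}(x)}\in\HH.
$$
It is holomorphic in $\tau$, and its modulus is bounded away from $1$ when $\tau$ ranges in a compact set. Let $W_\omega=W_{\tau,\omega}$ be the normalized quasiconformal map having this dilatation on each $B_n$.

By uniqueness, $W_\omega$ conjugates $w\mapsto w+1$ to an affine map. That map has no fixed point, so $W_\omega(w+1)=W_\omega(w)+1$. Uniqueness also gives $W_{\sigma\omega}(w)=W_\omega(w-i)-W_\omega(-i)$. Put
$$
\Phi_{\tau,\omega}=W_\omega\circ\chi_0^{-1},\qquad a_\tau(\omega)=-W_\omega(-i).
$$
The map $\Phi_{\tau,\omega}$ has zero dilatation, so it is holomorphic. Taking $w=x+i$ gives \eqref{glue}. Items (i) and (ii) follow from the dependence on parameters, since $\chi_0^{-1}(x+\tau/2)$ does not depend on $\tau$.

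The area of $W_\omega(B_1\cup\dots\cup B_n)/\Z$ is $\sum_{k=1}^n\mathcal A_\tau(\sigma^k\omega)$, because quasiconformal maps preserve null sets. By (i), the two boundary curves of this region stay within a bounded distance of the horizontal lines through $0$ and $W_\omega(-in)$. So the area also equals
$$
-\im W_\omega(-in)+O(1)=\sum_{k=0}^{n-1}\im a_\tau(\sigma^k\omega)+O(1).
$$
Integrating, dividing by $n$ and letting $n\to\infty$, we obtain (iii).
\end{proof}

By Parseval's identity, $\int_0^1|\Phi'_{\tau,\omega}(x+iy)|^2dx$ has the form $1+\sum_{k\ne0}|c_k|^2e^{-4\pi ky}$. This is convex in $y$. Therefore, for $\tau=t+i\eps$,
\begin{equation}\label{midline}
1\le\iint|\Phi'_{\tau,\omega}(x+i\eps/2)|^2\,dx\,d\PP\le\frac{\im\rho(\tau)}\eps.
\end{equation}
In particular $\rho$ maps $\HH$ to $\HH$. Integrating \eqref{glue} against an invariant measure $\mu$ of $F_t$, and using that $\Phi_{\tau,\omega}(z)-z$ is periodic, we get
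\begin{equation}\label{flux}
\rho(t+i\eps)-\rot(t)=\int\bigl(\Phi_{\tau,\omega}(x+i\eps)-\Phi_{\tau,\omega}(x)\bigr)\,d\mu.
\end{equation}

\subsection{Zero exponents}
For a single analytic map, the next lemma is contained in the main theorem of \cite{BG}. As there, the proof compares lengths and areas.

\begin{lemma}\label{neutral}
If $F_t$ has an ergodic invariant measure $\mu$ with $\lambda(\mu)=0$, then $\rho(t+i\eps)\to\rot(t)$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Fix $N\ge1$. Given $(\omega,x)$, put $x_k=f^k_{t,\omega}(x)$, $D_k=(f^k_{t,\omega})'(x)$ and
$$
w_k=D_k\min\Bigl\{\sum_{j=0}^kD_j^{-1},\ \sum_{j=k}^ND_j^{-1}\Bigr\},\qquad0\le k\le N.
$$
Then $w_0=w_N=1$ and $1\le w_k\le(N+1)e^{\kappa N}$. Moreover
\begin{equation}\label{width}
|w_k-(D_k/D_{k-1})w_{k-1}|\le e^\kappa,
\end{equation}
since each of the two expressions in the minimum satisfies this bound. The inequality $b/(b+b')\le\log((b+b')/b')$ gives
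$$
\sum_{k=0}^N\frac1{w_k}\le2+\log\sum_{j=0}^N\frac1{D_j}+\log\sum_{j=0}^N\frac{D_N}{D_j}.
$$
Since $\log D_j=o(j)$ almost everywhere and $|\log D_j|\le\kappa j$, it follows that
$$
\delta_N:=\frac1N\int\sum_{k=0}^N\frac1{w_k}\,d\mu\longrightarrow0\quad\text{as }N\to\infty.
$$

Let $\tau=t+i\eps$, with $\eps$ small in terms of $N$. Write $\Phi_k=\Phi_{\tau,\sigma^k\omega}$. For $s\in[0,1]$ put $y_k=x_k+s\eps w_k$ and $z_k=f_{\omega_{k-1}}(y_{k-1})+\tau$. By \eqref{glue},
$$
\sum_{k=0}^{N-1}a_\tau(\sigma^k\omega)=\sum_{k=1}^N\bigl(\Phi_k(z_k)-\Phi_k(y_k)\bigr)+\Phi_N(x_N+s\eps)-\Phi_0(x_0+s\eps).
$$
The last difference has $\mu$-integral $N\rot(t)$. Hence
\begin{equation}\label{telescope}
N(\rho(\tau)-\rot(t))=\sum_{k=1}^N\int\!\!\int_0^1\bigl(\Phi_k(z_k)-\Phi_k(y_k)\bigr)\,ds\,d\mu.
\end{equation}

Below, $C$ denotes constants depending only on $\kappa$. By \eqref{width} and the uniform continuity of $f_\alpha'$, we have $|z_k-y_k|\le C\eps$. Consider the map $(s,r)\mapsto(1-r)y_k+rz_k$ on $[0,1]^2$. Its imaginary part is $r\eps$, and its real part increases in $s$ at rate at least $\eps e^{-\kappa}\min(w_{k-1},w_k)$. So it is injective, with Jacobian at least $\eps^2e^{-\kappa}\min(w_{k-1},w_k)$. Its image lies in $S_\tau$ and has width less than $1$. The Cauchy--Schwarz inequality gives
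$$
\int_0^1|\Phi_k(z_k)-\Phi_k(y_k)|\,ds\le C\mathcal A_\tau(\sigma^k\omega)^{1/2}\Bigl(\frac1{w_{k-1}}+\frac1{w_k}\Bigr)^{1/2}.
$$
Inserting this in \eqref{telescope} and applying Cauchy--Schwarz again, we obtain
$$
|\rho(\tau)-\rot(t)|^2\le C\delta_N\im\rho(\tau)\le C\delta_N|\rho(\tau)-\rot(t)|.
$$
Now let $\eps\to0$ and then $N\to\infty$.
\end{proof}

Define the Borel set
$$
Z(\PP)=\Bigl\{t\in[0,1]:\liminf_{\eps\to0}\frac{\im\rho(t+i\eps)}\eps<\infty\Bigr\}.
$$

\begin{proposition}\label{density}
\leavevmode
\begin{enumerate}
\item[(i)] Almost every $t\in[0,1]\setminus Z(\PP)$ is Morse--Smale for $\PP$.
\item[(ii)] For every $t\in Z(\PP)$ there are an invariant measure $h(\omega,x)\,dx\,d\PP$ and a sequence $\eps_j\to0$ such that, for $\PP$-almost every $\omega$,
$$
u_{t+i\eps_j,\omega}(y)-u_{t+i\eps_j,\omega}(x)\longrightarrow\int_x^yh(\omega,s+t/2)\,ds
$$
uniformly for $0\le y-x\le1$.
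\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $Z_0$ be the set of $t$ with $\rho(t+i\eps)\to\rot(t)$. By Proposition \ref{MS} and Lemma \ref{neutral}, every $t\notin Z_0$ is Morse--Smale. Since $\rot$ is monotone, almost every $t\in Z_0\cap[0,1]$ is a density point of $Z_0$ at which $\rot$ is differentiable. We show that such a point belongs to $Z(\PP)$.

Fix $K>\rot'(t)$, and let $\eps$ be small. Let $v$ be the harmonic measure in $\HH$ of the interval $(\rot(t)-K\eps,\rot(t)+K\eps)$. Then $v(w)\le2K\eps/(\pi\im w)$. The bounded nonnegative harmonic function $v\circ\rho$ has boundary value $1$ on $Z_0\cap[t-\eps,t+\eps]$. This set has harmonic measure at least $1/4$ at $t+i\eps$. Hence $v(\rho(t+i\eps))\ge1/4$, and so $\im\rho(t+i\eps)\le8K\eps/\pi$.

(ii) Let $\ell\in[1,\infty)$ be the lower limit in the definition of $Z(\PP)$, attained along $\tau_j=t+i\eps_j$. Put $v_j(\omega,x)=\Phi_{\tau_j,\omega}(x+i\eps_j/2)$ and $\varphi_j=\partial_xv_j$. All norms are in $L^2(d\PP\,dx)$. By \eqref{midline} we may assume that $\varphi_j$ converges weakly to some $\varphi$. Then $\|\varphi\|^2\le\ell$, and $\int_0^1\varphi\,dx=1$ almost surely.

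By Cauchy--Schwarz, $v_j$ differs from each of $\Phi_{\tau_j,\omega}(x)$ and $\Phi_{\tau_j,\omega}(x+i\eps_j)$ by at most $(\eps_j\im\rho(\tau_j))^{1/2}$ in norm. So \eqref{glue} shows that the periodic functions
$$
v_j(\sigma\omega,f_{\omega_0}(x)+t)-v_j(\omega,x)-a_{\tau_j}(\omega)
$$
tend to $0$ in norm. Their $x$-derivatives converge weakly, and the limit must vanish. That is, $(\varphi\circ F_t)f'_{\omega_0}=\varphi$.

The same equation holds for $|\varphi|$. By ergodicity $b=\int_0^1|\varphi|\,dx\ge1$ is constant, and $h=|\varphi|/b$ is the density of an invariant measure. Apply \eqref{flux} to this measure. By Cauchy--Schwarz, $\im\rho(\tau_j)\le(\eps_j\im\rho(\tau_j))^{1/2}\|h\|$. Thus
$$
\ell\le\|h\|^2=\|\varphi\|^2/b^2\le\ell/b^2.
$$
So $b=1$, which forces $\varphi=h$. Also $\|\varphi\|^2=\ell$, so $\varphi_j\to h$ in norm. Along a subsequence, $\varphi_j(\omega,\cdot)\to h(\omega,\cdot)$ in $L^2(S^1)$ almost surely. Since $u_{\tau_j,\omega}(x)=v_j(\omega,x+t/2)$, this proves (ii).
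\end{proof}

\section{Proof of Theorem \ref{general}}\label{proofone}

We encode the measures of Proposition \ref{density} in holomorphic functions of the parameter. We then use these functions to extend the measures continuously to the whole support of $\PP$.

\subsection{Two lemmas on convergence}
We use the following classical facts on Hardy spaces of the disc \cite{Duren}.
\begin{itemize}
\item A function in $H^p$, $p>0$, has nontangential limits almost everywhere. Unless it vanishes identically, these limits are nonzero almost everywhere, and the function is the product of an inner and an outer function.
\item The Riesz projection $P_+$ onto nonnegative frequencies is bounded on $L^p$ for $1<p<\infty$ (M.~Riesz).
\item If $\psi$ is holomorphic and $|\re\psi|\le v$ with $v$ harmonic, then $\|\psi\|_{H^p}\le C_p(v(0)+|\psi(0)|)$ for $0<p<1$ (Kolmogorov).
\end{itemize}

In general, locally uniform convergence gives no pointwise control of boundary values. The next lemma shows that it does where these values are nonnegative. The factorization in its proof is the one used by Neuwirth and Newman \cite{NN}.

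\begin{lemma}\label{hardy}
Let $X$ be a measurable subset of the unit circle. Let $(\psi_j)$ be a bounded sequence in $H^{3/4}$ that converges locally uniformly to $\psi$. If $\psi_j\ge0$ almost everywhere on $X$ for all $j$, then $\psi_j\to\psi$ in measure on $X$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence of any given subsequence. Let $q_j$ be a square root of the outer factor of $\psi_j$, and let $p_j=\psi_j/q_j$. If $\psi_j=0$, take $p_j=q_j=0$. Both sequences are bounded in $H^{3/2}$. On $X$ we have $|p_j|=|q_j|$ and $p_jq_j\ge0$, so $p_j=\overline{q_j}$.

We may assume that $p_j\to p$ and $q_j\to q$ weakly in $L^{3/2}$. Then $pq=\psi$, and $p=\bar q$ on $X$. The functions
$$
r_j=(p_j-p)-\overline{(q_j-q)}
$$
vanish on $X$ and tend weakly to $0$ in $L^{3/2}$. Moreover, $p_j-p-P_+r_j$ is a constant that tends to $0$.

Given $\delta>0$, choose a finite union $Y$ of closed arcs that differs from the complement $X^c$ by a set of measure less than $\delta$. By H\"older's inequality and the theorem of Riesz,
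$$
\|P_+(r_j1_{X^c\setminus Y})\|_{L^{5/4}}\le C\delta^{2/15},
$$
with $C$ independent of $j$ and $\delta$. On the other hand, $P_+(r_j1_Y)\to0$ at each point of the circle outside $Y$, because there the Cauchy kernel is bounded on $Y$. Since $X\cap Y$ has measure less than $\delta$ and $\delta$ is arbitrary, $p_j\to p$ in measure on $X$. Hence $\psi_j=|p_j|^2\to|p|^2=\psi$ in measure on $X$.
\end{proof}

By a \emph{pair} we mean two nondegenerate compact intervals $I,J\subset\R$, with rational endpoints, such that $\max I<\min J$ and $\max J<\min I+1$. We abbreviate this as $I<J<I+1$. Let $\mathcal M$ be the set of probability measures on $S^1$ with full support, endowed with the weak topology. For $\nu\in\mathcal M$ and a pair $(I,J)$, define
$$
T^{I,J}[\nu]=\frac1{|I||J|}\int_I\int_J\log\cot\frac{\pi\,\nu[x,y]}2\,dy\,dx.
$$
Here $\nu[x,y]\in(0,1)$ is the mass of the arc from $x$ to $y$.

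\begin{lemma}\label{coding}
The map $\nu\mapsto(T^{I,J}[\nu])_{I,J}$ is continuous and injective on $\mathcal M$. If $\nu_j\in\mathcal M$ and $T^{I,J}[\nu_j]$ has a finite limit for every pair, then $\nu_j$ converges to an element of $\mathcal M$.
\end{lemma}

\begin{proof}
Let $\nu_j\to\nu$ in $\mathcal M$. The two gaps between $I$ and $J$ on the circle have $\nu_j$-mass bounded below. So the integrands are uniformly bounded, and they converge when $x$ and $y$ are not atoms of $\nu$. This proves continuity. Shrinking $I$ and $J$ to such points recovers $\nu[x,y]$, which proves injectivity.

If $I,J\subset[a,b]$ and $b-a<1$, then $T^{I,J}[\nu_j]\ge\log\cot(\pi\nu_j[a,b]/2)$. Under the last hypothesis, $\nu_j[a,b]$ is therefore bounded below for each nondegenerate arc. So all limit points of $(\nu_j)$ lie in $\mathcal M$, and by the first part they coincide.
\end{proof}

\subsection{Holomorphic functions of the parameter}
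Write $u=u_{\tau,\omega}$. If $0<y-x<1$, then $u(y)-u(x)\notin\Z$, because $u$ is injective and commutes with integer translations. Hence $\cot\frac\pi2(u(y)-u(x))$ has a continuous logarithm $\Lambda(x,y)$ on this strip of the $(x,y)$-plane. Put
$$
G_{\tau,\omega}(x,y)=\tfrac12\bigl(\Lambda(x,y)-\Lambda(y,x+1)\bigr).
$$
This does not depend on the branch of the logarithm. It is therefore continuous in all variables and holomorphic in $\tau$. It satisfies
\begin{equation}\label{cot}
\exp\bigl(2G_{\tau,\omega}(x,y)\bigr)=\cot^2\tfrac\pi2(u(y)-u(x)).
\end{equation}
For a pair $(I,J)$, define
$$
T^{I,J}_\omega(\tau)=\frac1{|I||J|}\int_I\int_JG_{\tau,\omega}(x,y)\,dy\,dx.
$$
We identify $\HH$ with the disc by a M\"obius map sending $i$ to $0$. The positivity behind the next lemma is that of the Grunsky inequalities, applied on a double cover.

\begin{lemma}\label{bound}
For each pair $(I,J)$, the functions $T^{I,J}_\omega$, $\omega\in\Sigma$, form a bounded subset of $H^{3/4}$.
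\end{lemma}

\begin{proof}
For a real signed measure $m$ on $\R$ with compact support and bounded density, let
$$
\mathcal E_{\tau,\omega}(m)=\iint\log\bigl|\cot\tfrac\pi2(u(y)-u(x))\bigr|\,dm(x)\,dm(y).
$$
By Proposition \ref{unif} and Cauchy's formula, $u'_{\tau,\omega}(x)$ is jointly continuous. It does not vanish, by injectivity. So the kernel differs from $\log|\cot\frac\pi2(y-x)|$ by a bounded function, uniformly in $\omega$ and locally uniformly in $\tau$. Consequently $\mathcal E_{\tau,\omega}(m)$ is harmonic in $\tau$, and its value at $\tau=i$ is bounded uniformly in $\omega$.

Let $\zeta(x)=e^{\pi iu(x)}$. Then
$$
\bigl|\cot\tfrac\pi2(u(y)-u(x))\bigr|=\frac{|\zeta(y)+\zeta(x)|}{|\zeta(y)-\zeta(x)|}.
$$
Thus $2\mathcal E_{\tau,\omega}(m)$ is the logarithmic energy $-\iint\log|z-w|\,d\hat m\,d\hat m$ of the signed measure $\hat m=\zeta_*m-(-\zeta)_*m$. A compactly supported signed measure of total mass zero has nonnegative logarithmic energy when the integral converges absolutely \cite[Lemma I.1.8]{ST}. So $\mathcal E_{\tau,\omega}(m)\ge0$.

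Apply this to $m_I\pm m_J$, where $m_I$ and $m_J$ are the normalized Lebesgue measures on $I$ and $J$. We obtain
$$
2\,|\re T^{I,J}_\omega(\tau)|\le\mathcal E_{\tau,\omega}(m_I)+\mathcal E_{\tau,\omega}(m_J).
$$
The lemma follows from Kolmogorov's theorem.
\end{proof}

Let $t\in\R$ and $\omega\in\Sigma$. We say that $\nu_t(\omega)$ \emph{is defined} if there is a measure $\nu_t(\omega)\in\mathcal M$ such that
\begin{equation}\label{defnu}
\lim_{\eps\to0}T^{I,J}_\omega(t+i\eps)=T^{I,J}[\nu_t(\omega)]\quad\text{for every pair }(I,J).
\end{equation}
By Lemma \ref{coding} this measure is unique. The set $\mathcal M$ is Borel, and a Borel injection has Borel image and Borel inverse. So the domain of $(t,\omega)\mapsto\nu_t(\omega)$ and the map itself are Borel, and we may use Fubini's theorem freely. \emph{The definition of $\nu_t(\omega)$ does not involve $\PP$.}

Let $\tilde f_{t,\alpha}(x)=f_\alpha(x+t/2)+t/2$. This is the conjugate of $f_\alpha+t$ by the rotation through $-t/2$.

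\begin{lemma}\label{typical}
For almost every $t\in Z(\PP)$ and $\PP$-almost every $\omega$, the measure $\nu_t(\omega)$ is defined, has no atoms, and satisfies
\begin{equation}\label{equiv}
\nu_t(\sigma\omega)=(\tilde f_{t,\omega_0})_*\nu_t(\omega).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{bound} and Fubini's theorem, for almost every $t$ and $\PP$-almost every $\omega$ all the limits in \eqref{defnu} exist and are finite. Take such a point $(t,\omega)$, with $t\in Z(\PP)$, at which the convergence in Proposition \ref{density}(ii) holds. Let $\nu=h(\omega,x+t/2)\,dx$.

If $\nu$ vanished on an arc, then for a pair inside this arc \eqref{cot} would give $\re T^{I,J}_\omega(t+i\eps_j)\to+\infty$. So $\nu\in\mathcal M$.

On the connected set $\{\delta\le y-x\le1-\delta\}$, the functions $\cot\frac\pi2(u(y)-u(x))$ converge uniformly to $\cot(\pi\nu[x,y]/2)$, which is bounded below by a positive constant. For large $j$ we may therefore compute $G$ on this set with the principal logarithm. It follows that $T^{I,J}_\omega(t+i\eps_j)\to T^{I,J}[\nu]$. Thus $\nu_t(\omega)=\nu$, and \eqref{equiv} expresses the invariance of $h\,dx\,d\PP$.
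\end{proof}

\subsection{Extension to the support}
Write $Z=Z(\PP)$. The next two propositions are the heart of the proof.

\begin{proposition}\label{extension}
For every $\omega\in\supp\PP$, the measure $\nu_t(\omega)$ is defined and satisfies \eqref{equiv} for almost every $t\in Z$. If $\omega^j\to\omega$ in $\supp\PP$, then $\nu_t(\omega^j)\to\nu_t(\omega)$ in measure, as functions of $t\in Z$.
\end{proposition}

\begin{proof}
Call $\omega$ \emph{good} if $\nu_t(\omega)$ is defined for almost every $t\in Z$. By Lemma \ref{typical}, good sequences that satisfy \eqref{equiv} are dense in $\supp\PP$. So it suffices to show the following: if good sequences $\omega^j$ converge to $\omega$, then $\omega$ is good and $\nu_t(\omega^j)\to\nu_t(\omega)$ in measure on $Z$.

Given a pair $(I,J)$, choose a rational interval $K$ with $I<J<K<I+1$. For $\nu\in\mathcal M$, we claim that the sum of any two of the numbers
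$$
T^{I,J}[\nu],\qquad T^{J,K}[\nu],\qquad T^{K,I+1}[\nu]
$$
is nonnegative. Indeed, for almost every $(x,y,z)\in I\times J\times K$ the masses of $[x,y]$, $[y,z]$ and $[z,x+1]$ add up to $1$. The claim follows by integrating the inequality
$$
\log\cot\frac{\pi s}2+\log\cot\frac{\pi s'}2\ge0\qquad(s,s'>0,\ s+s'\le1).
$$

Therefore the sum of any two of the functions $T^{I,J}_{\omega^j}$, $T^{J,K}_{\omega^j}$, $T^{K,I+1}_{\omega^j}$ has nonnegative boundary values almost everywhere on $Z$. These three sums are bounded in $H^{3/4}$ by Lemma \ref{bound}. They converge locally uniformly to the corresponding sums for $\omega$. By Lemma \ref{hardy}, their boundary values converge in measure on $Z$. Since $T^{I,J}_{\omega^j}$ is a linear combination of the three sums, its boundary values converge in measure on $Z$ to those of $T^{I,J}_\omega$.

There are countably many pairs. So every subsequence has a further subsequence along which, for almost every $t\in Z$,
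$$
T^{I,J}[\nu_t(\omega^j)]\longrightarrow\lim_{\eps\to0}T^{I,J}_\omega(t+i\eps)\quad\text{for all pairs }(I,J).
$$
The limits are finite. By Lemma \ref{coding}, along this subsequence $\nu_t(\omega^j)$ converges to a measure in $\mathcal M$ that satisfies \eqref{defnu} for $\omega$. This is what we had to show.
\end{proof}

A weak limit of measures without atoms may have atoms. We exclude this by applying Lemma \ref{typical} to other ergodic measures on the support.

\begin{proposition}\label{noatoms}
\leavevmode
\begin{enumerate}
\item[(i)] If $\QQ$ is ergodic and $\supp\QQ\subset\supp\PP$, then almost no $t\in Z$ is Morse--Smale for $\QQ$.
\item[(ii)] For every $\omega\in\supp\PP$, the measure $\nu_t(\omega)$ has no atoms for almost every $t\in Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By Proposition \ref{extension} and Fubini's theorem, for almost every $t\in Z$ the measures $\nu_t(\omega)$ are defined and satisfy \eqref{equiv} for $\QQ$-almost every $\omega$. Rotated through $t/2$, they form the disintegration of an $F_t$-invariant measure with first marginal $\QQ$. They have full support. At a Morse--Smale parameter they would be carried by finite sets.

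(ii) For $\omega\in\supp\PP$ let
$$
M(\omega)=\int_Z\max_{x\in S^1}\nu_t(\omega)(\{x\})\,dt.
$$
The mass of the largest atom is upper semicontinuous in the weak topology. So $M$ is upper semicontinuous, by Proposition \ref{extension} and Fatou's lemma. It is $\sigma$-invariant by \eqref{equiv}.

Suppose that $M$ takes a value $b>0$. Then $\{M\ge b\}$ is a nonempty compact invariant set, and it carries an ergodic measure $\QQ$. By (i) and Proposition \ref{density}(i), almost every $t\in Z$ belongs to $Z(\QQ)$. Lemma \ref{typical}, applied to $\QQ$, then gives $M=0$ for $\QQ$-almost every sequence. This is a contradiction.
\end{proof}

\subsection{Recovering the maps}
The last ingredient is that the uniformization determines the future maps up to rotations.

\begin{lemma}\label{inverse}
Let $\omega,\omega^*\in\Sigma$ and $\beta\in\R$. Suppose that, for every $\tau\in\HH$, the function $\Phi_{\tau,\omega^*}(z+\beta)-\Phi_{\tau,\omega}(z)$ is constant on $S_\tau$. Then there is $\beta_1\in\R$ such that
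$$
f_{\omega_0^*}(x+\beta)=f_{\omega_0}(x)+\beta_1\quad\text{for all }x\in\R,
$$
and the triple $(\sigma\omega,\sigma\omega^*,\beta_1)$ satisfies the same hypothesis.
\end{lemma}

\begin{proof}
Let $q(y)=f_{\omega_0^*}(f_{\omega_0}^{-1}(y)+\beta)$. By \eqref{glue}, there are constants $c_\tau$ with
\begin{equation}\label{top}
\Phi_{\tau,\sigma\omega}(y+\tau)=\Phi_{\tau,\sigma\omega^*}(q(y)+\tau)+c_\tau,\qquad y\in\R.
\end{equation}
Take $\tau=iY$ with $Y\ge1$, and let $V$ be the domain below the curve parametrized by \eqref{top}. The image of $V$ under $e^{-2\pi iz}$ is a Jordan domain with the origin removed. By the theorems of Riemann and Carath\'eodory, there is a conformal map $\Psi$ from $V$ onto the lower half-plane that commutes with $z\mapsto z+1$ and extends to a homeomorphism of the closures. For $-Y\le\im z\le0$ put
$$
v(z)=\Psi(\Phi_{\tau,\sigma\omega}(z+\tau)),\qquad v^*(z)=\Psi(\Phi_{\tau,\sigma\omega^*}(z+\tau)+c_\tau).
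$$

Expand $v(z)=z+\sum_kb_ke^{2\pi ikz}$. Since $v$ is real on $\R$, we have $b_{-k}=\overline{b_k}$. The function $\im v(x-iY)$ is nonpositive and has mean $-Y$. For $k\ne0$ its $k$-th Fourier coefficient is $-ib_k\sinh(2\pi kY)$. Hence $|b_k|\le Y/\sinh(2\pi|k|Y)$, and $v(x)-x$ has oscillation $O(Ye^{-2\pi Y})$ on $\R$. The same holds for $v^*$.

By \eqref{top}, $v=v^*\circ q$ on $\R$. So $q(y)-y$ has oscillation $O(Ye^{-2\pi Y})$ as well. Letting $Y\to\infty$, we find that $q(y)=y+\beta_1$ for some $\beta_1$. This is the first assertion.

For every $\tau$, equation \eqref{top} now says that $\Phi_{\tau,\sigma\omega^*}(z+\beta_1)-\Phi_{\tau,\sigma\omega}(z)$ is constant on the upper edge of $S_\tau$. By Schwarz reflection it is constant on $S_\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{general}}
Item (ii) follows from Propositions \ref{density}(i) and \ref{noatoms}(i).

For item (i), by Proposition \ref{density}(i) it suffices to prove that $Z$ has measure zero. Suppose that it has positive measure. For $\vartheta,\vartheta^*\in\supp\PP$ put
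$$
\Delta(\vartheta,\vartheta^*)=\int_Z\ \sup_{\text{arcs }L}\bigl|\nu_t(\vartheta)(L)-\nu_t(\vartheta^*)(L)\bigr|\,dt.
$$
Weak convergence to a measure without atoms is uniform on arcs. Hence, by Propositions \ref{extension} and \ref{noatoms}(ii), the pseudometric $\Delta$ is continuous on the compact space $\supp\PP\times\supp\PP$.

The supremum over arcs does not change when both measures are pushed forward by the same homeomorphism. Since $\omega$ and $\omega^*$ have the same past, \eqref{equiv} gives
$$
\Delta(\omega,\omega^*)=\Delta(\sigma^{-n}\omega,\sigma^{-n}\omega^*)\quad\text{for all }n\ge0.
$$
The distance between $\sigma^{-n}\omega$ and $\sigma^{-n}\omega^*$ tends to $0$. Therefore $\Delta(\omega,\omega^*)=0$. In other words, $\nu_t(\omega)=\nu_t(\omega^*)$ for almost every $t\in Z$.

For each pair, the $H^{3/4}$ functions $T^{I,J}_\omega$ and $T^{I,J}_{\omega^*}$ thus have equal boundary values on a set of positive measure. So they are equal on $\HH$. Shrinking $I$ and $J$, we get $G_{\tau,\omega}=G_{\tau,\omega^*}$ for every $\tau$.

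Let $d=u_{\tau,\omega}(y)-u_{\tau,\omega}(x)$, and define $d^*$ in the same way from $\omega^*$. By \eqref{cot}, at each point of $\{0<y-x<1\}$ one of $d^*-d$ and $d^*+d$ lies in $2\Z$. They cannot both do so, since $d\notin\Z$. By connectedness, one of the two is constant. Letting $y\to x$ shows that the constant is $0$. Letting $y\to x+1$ then shows that $d^*=d$. Consequently $\Phi_{\tau,\omega^*}-\Phi_{\tau,\omega}$ is constant on the middle line of $S_\tau$, and hence on $S_\tau$.

Apply Lemma \ref{inverse} repeatedly, starting from $\beta_0=0$. We obtain numbers $\beta_n$ with $f_{\omega_n^*}(x+\beta_n)=f_{\omega_n}(x)+\beta_{n+1}$ for all $n\ge0$. By induction, $f^n_{0,\omega^*}=f^n_{0,\omega}+\beta_n$ for all $n\ge1$. This contradicts the hypothesis.\hfill\qed

\section{Proof of Theorem \ref{finite}}\label{prooftwo}

We conclude as Kotani does in \cite{K89}. Suppose that the conclusion fails. By Theorem \ref{general}(i) and the separation hypothesis, any two sequences in $\supp\PP$ that agree for $n<0$ also agree at $n=0$.

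Since $E$ is finite, compactness gives an $N$ such that $\omega_{-N},\dots,\omega_{-1}$ determine $\omega_0$ on $\supp\PP$. The successive words of length $N$ in any $\omega\in\supp\PP$ then form a two-sided orbit of a map of a finite set. Such an orbit is periodic, with period at most the cardinality of that set. So $\supp\PP$ is finite, and by ergodicity it is a single periodic orbit. This contradicts aperiodicity.\hfill\qed

\section{Mode-locking}\label{modelock}

Theorem \ref{locking} follows from Theorem \ref{finite} and the next proposition, which is a nonlinear counterpart of the uniformity theorem of \cite{DL}.

\begin{proposition}\label{plateau}
Let $E$ be finite and let $\PP$ satisfy Boshernitzan's condition. Then $\rot$ is constant near every Morse--Smale parameter.
\end{proposition}

Fix a Morse--Smale parameter $t$, and write $f^n_\omega=f^n_{t,\omega}$.

\begin{claim}\label{noV}
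For every $\omega\in\supp\PP$ and every $x\in S^1$ we have $\inf_{k\in\Z}(f^k_\omega)'(x)=0$.
\end{claim}

\begin{proof}
Let
$$
b_n(\omega)=\max_x\min\{(f^n_\omega)'(x),(f^{-n}_\omega)'(x)\}.
$$
This depends only on $\omega_{-n},\dots,\omega_{n-1}$, and $|\log b_n(\sigma\omega)-\log b_n(\omega)|\le2\kappa$. The circle is the union of a compact set avoiding $R(\omega)$ and a compact set avoiding $A(\omega)$. Hence, for some $C$, the set
$$
B=\{\omega:b_n(\omega)\le Ce^{-cn}\text{ for all }n\ge0\}
$$
has positive measure. By Birkhoff's theorem, for almost every $\omega$ each $j\in[0,2n)$ is within $o(n)$ of a time at which the orbit of $\omega$ visits $B$. Therefore
\begin{equation}\label{window}
\max_{0\le j<2n}b_n(\sigma^j\omega)\longrightarrow0\quad\text{almost surely.}
\end{equation}

Suppose that the infimum in the claim equals $\delta>0$ at some point $(\omega^*,x)$. Let $C_n$ be the cylinder determined by $\omega^*_{-n},\dots,\omega^*_{n-1}$, and let $Y_n=\bigcup_{0\le j<2n}\sigma^{-j}C_n$. Then $\PP(C_n)>0$ and $b_n\ge\delta$ on $C_n$. By \eqref{window}, $\PP(Y_n)\to0$.

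Let $H_n$ be the set of points of $C_n$ that do not return to $C_n$ at times $1,\dots,2n-1$. If $\PP(H_n)=0$, then $Y_n$ is invariant modulo null sets, so $\PP(Y_n)=1$. Otherwise $\PP(H_n)\ge\eta(4n)$, since $H_n$ depends on at most $4n$ consecutive coordinates. The sets $\sigma^{-j}H_n$, $0\le j<2n$, are disjoint. In both cases
$$
\PP(Y_n)\ge\min\{1,2n\,\eta(4n)\}.
$$
Since $\eta$ is nonincreasing, Boshernitzan's condition shows that the right side does not tend to $0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{plateau}]
Consider the invariant measure equidistributed on the sets $A(\omega)$. The forward Birkhoff averages of $\log f'_{\omega_0}$ have limit at most $-c$ almost everywhere, and hence so do the backward ones. So there is an invariant set $\Sigma_0\subset\supp\PP$ of full measure such that $(f^k_\omega)'(a)\to\infty$ as $k\to-\infty$, for all $\omega\in\Sigma_0$ and $a\in A(\omega)$. We show that, for some $N\ge1$,
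\begin{equation}\label{uniform}
(f^N_\omega)'(a)\le1/2\quad\text{for all }\omega\in\Sigma_0\text{ and }a\in A(\omega).
\end{equation}

If not, choose for each $N$ a point $(\omega,a)$ at which \eqref{uniform} fails. Let $k=k(N)$ minimize $(f^k_\omega)'(a)$ over all integers $k\le N$. There are two cases.
\begin{itemize}
\item If $N-k\to\infty$ along a subsequence, then at a limit point of $F_t^k(\omega,a)$ along it the derivatives of all iterates are at least $1$.
\item If $N-k\le L$ for all $N$, then $(f^j_\omega)'(a)\ge e^{-\kappa L}/2$ for all $j\le N$. At a limit point of $(\omega,a)$ this bound holds for all $j\in\Z$.
\end{itemize}
Both cases contradict Claim \ref{noV}. This proves \eqref{uniform}.

Choose $\delta>0$ such that $(f^N_\omega)'\le2/3$ within distance $\delta$ of $A(\omega)$, for all $\omega\in\Sigma_0$. For $s$ close to $t$, the lifts satisfy $|f^N_{s,\omega}-f^N_{t,\omega}|\le\delta/3$ everywhere. By induction,
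$$
|f^{jN}_{s,\omega}(a)-f^{jN}_{t,\omega}(a)|\le\delta\quad\text{for all }j\ge0,\ \omega\in\Sigma_0,\ a\in A(\omega).
$$
Hence $\rot(s)=\rot(t)$.
\end{proof}

\section{Related and future work}\label{future}

The theorems of Malicet and Matias hold for homeomorphisms, whereas ours are proved for $C^1$ diffeomorphisms. Section \ref{proofone} uses differentiability only through Propositions \ref{unif} and \ref{density}. An extension to homeomorphisms would therefore require substitutes for these two propositions.

A second limitation is stationarity. For Jacobi matrices, Remling \cite{Remling} removed it from Kotani's theorem: finitely valued half-line coefficients with some absolutely continuous spectrum are eventually periodic. Our Lemmas \ref{hardy}, \ref{bound} and \ref{inverse} do not involve a measure on $\Sigma$, but Lemma \ref{typical} does. This suggests the following problem.

\begin{question*}
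Let $\{f_\alpha\}$ be a finite separating family, and let $(\omega_n)_{n\ge0}$ be any sequence that is not eventually periodic. Is it true that, for almost every $t$, the maps $f^n_{t,\omega}$, $n\ge0$, fail to be equicontinuous?
\end{question*}

\end{document}
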